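\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{paragr}[thm]{}
\newenvironment{tparagr}[1]{\begin{paragr}\textbf{#1.}}{\end{paragr}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Spc}{\mathcal{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\one}{\mathbf{1}}
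\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bZ}{\widehat{\mathbf{Z}}}
\newcommand{\Ct}{\widetilde{C}}
\newcommand{\Cb}{\overline{C}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Coalg}{Coalg}
\DeclareMathOperator{\Fam}{Fam}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Mapnu}{\Map_{\mathrm{nu}}}

\title[Strict $\infty$-groupoids with a diagonal]{Strict $\infty$-groupoids
with a diagonal classify homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the strict fundamental $\infty$-groupoid of a space, with its
homotopy coherent diagonal, determines the homotopy type of the space. No
finiteness or nilpotence hypothesis is needed, and after trivializing a
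Frobenius action one gets a fully faithful embedding of all homotopy types.
This extends Mandell's theorem on integral cochains to arbitrary spaces and
proves a conjecture of Rivera, Wierstra and Zeinalian. We also construct a
commutative ring over which $E_\infty$ cochains, with no further structure,
are fully faithful on integral nilpotent homotopy types of finite type.
\end{abstract}

\maketitle

\section*{Introduction}

This paper shows that strict $\infty$-groupoids classify homotopy types as
soon as one keeps track of a diagonal. More precisely, every space $X$ has a
strict fundamental $\infty$-groupoid $\St(X)$, which the diagonal of $X$
makes into an $E_\infty$-coalgebra for the tensor product of Brown and
Higgins. We prove that two arbitrary spaces are equivalent if and only if
these coalgebras are.

Grothendieck set strict $\infty$-groupoids aside at the beginning of
\cite{Gro}, because the simply connected ones only describe products of
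Eilenberg--Mac Lane spaces. He replaced them by weak $\infty$-groupoids
(see~\cite{Mal}) and conjectured that these model all homotopy types. This
homotopy hypothesis was reduced by Henry \cite{Hen} to a statement about
pushouts, which is proved in the recent preprint \cite{OAI}. Ara \cite{Ara}
had shown that strict $\infty$-groupoids form a full subcategory of
Grothendieck's, and $\St$ is the derived left adjoint of this inclusion. It
loses a lot: it does not distinguish $\mathbb{CP}^2$ from $S^2 \vee S^4$. One
would like to know exactly what is lost. Strong \cite{Strong} proved that
$\St$ is comonadic, but the comonad is itself defined in terms of spaces. The
answer given here only involves the tensor product of strict
$\infty$-groupoids.

The question is a non-abelian form of another problem of \cite{Gro}, that of
describing integral homotopy types by linear algebra. The basic result on
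this problem is Mandell's theorem \cite{Man06}: nilpotent spaces of finite
type are classified by their $E_\infty$-algebras of integral cochains. Its two
hypotheses have been relaxed over a field. Goerss \cite{Goe}, for simplicial
coalgebras, and Bachmann and Burklund \cite{BB}, for $E_\infty$-coalgebras,
removed the finiteness hypothesis in $p$-adic homotopy theory. Rivera,
Wierstra and Zeinalian \cite{RWZ} allowed arbitrary fundamental groups, one
field at a time. They conjectured that the simplicial coalgebra of integral
chains determines every connected homotopy type, and proved it when the
universal cover is of finite type. This condition already fails for
$S^1 \vee S^2$. Their conjecture is a corollary of our theorem.

\smallskip

We prove more than a classification. We compute the space of all coalgebra
morphisms from $\St(X)$ to $\St(Y)$. It contains $\Map(X, Y)$ as a natural
retract, and the difference is a free loop space produced by the Frobenius
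automorphisms of the fields $\Fpb$. Trivializing their action gives a fully
faithful embedding of the $\infty$-category of all spaces (Theorem A).

The same defect is responsible for the fact that integral cochains are not
full \cite{Man06, Toe}. The fully faithful integral models that we know of
correct it by adding structure: Frobenius trivializations over the sphere
spectrum in the work of Yuan \cite{Yuan}, binomial or $\lambda$-ring
structures in that of Horel \cite{Hor} and Antieau \cite{Ant}. We show that
for nilpotent spaces of finite type it is enough to change the ring of
coefficients. There is an ordinary commutative ring $R$ such that
$X \mapsto C^*(X; R)$ embeds these spaces, neither localized nor completed,
fully faithfully in $E_\infty$-algebras over $R$ (Theorem B).

\smallskip

The overall plan of the proof is Mandell's: one computes the rational and the
$p$-adic points of the chains, and glues them along an arithmetic square. As
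in \cite{RWZ}, we apply this to universal covers. These are not of finite
type, so their chains cannot be dualized, and completion no longer commutes
with tensor products. We therefore consider cochains with all coefficients at
once, and take points with values in lax monoidal functors instead of rings.
This amounts to working with pro-complexes, a device also used in \cite{BB}.
The main new tool is a formula for the points of an infinite weak power of a
space. It reduces every computation, including the one for the mixed corner
of the arithmetic square, to the single space $K(\Z, n)$, at the price of
using rings without unit.

\smallskip

The sections go as follows. The first one collects what we need about strict
$\infty$-groupoids and relates them to chains on universal covers. The second
one introduces diagonals and states Theorems A and B. Points are defined in
the third section, and the formula for weak powers is proved in the fourth.
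The fifth section computes rational and $p$-adic points, and the sixth one
integral points. The seventh section constructs the ring $R$ and proves
Theorem B. The last section proves Theorem A and the conjecture of \cite{RWZ}.

\smallskip

\noindent\textbf{Notation.} We use $\infty$-categories in the sense of
\cite{HA}. We denote by $\Spc$ the $\infty$-category of spaces and by $\D$
the derived $\infty$-category of $\Z$, graded homologically. Its
subcategories of bounded and bounded below complexes are $\D^b$ and $\D^+$.
We write $\Map$ for mapping spaces and $\map$ for mapping complexes. Algebras
and coalgebras are always $E_\infty$, so that
$\Coalg(\V) = \Alg(\V^{\mathrm{op}})^{\mathrm{op}}$. Recall that limits of
algebras and colimits of coalgebras are computed on underlying objects.
Spaces of morphisms of non-unital algebras in $\D$ are written $\Mapnu$.

Chains $C_*$ and cochains $C^*$ have integral coefficients unless otherwise
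stated, and $\Cb$ denotes their reduced versions. Nilpotent spaces are
connected. A space is \emph{of finite type} if each of its homology groups is
finitely generated. We denote by $\Pi_1 Y$ the $1$-truncation of a space $Y$
and by $Y_b$ the fibre of $Y \to \Pi_1 Y$ at $b$, which is a universal cover
of a component of $Y$.

\section{Strict $\infty$-groupoids and their chains}

\begin{tparagr}{The tensor product}
See \cite[Section 1]{Ara} for strict $\infty$-groupoids, their homotopy
groups and their weak equivalences. They are equivalent to crossed complexes
\cite{BH81}, and we quote \cite{BHS} through this equivalence. A CW complex
$X$ has a fundamental strict $\infty$-groupoid $\Pi(X)$, freely generated by
its cells. The tensor product of Brown and Higgins is a closed symmetric
monoidal structure whose unit is the terminal object $\ast$, and
$\Pi(X) \otimes \Pi(Y) \cong \Pi(X \times Y)$ for CW complexes.

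Strict $\infty$-groupoids form a combinatorial model category in which all
objects are fibrant \cite{BG, AM}. Its generating cofibrations and trivial
cofibrations come from inclusions of CW complexes, so it is a monoidal model
category by the above isomorphism (see also \cite{AL}). We denote by $\Str$
the associated presentably symmetric monoidal $\infty$-category.
\end{tparagr}

\begin{tparagr}{Strictification}
There is a unique symmetric monoidal functor
\[ \St : \Spc \to \Str \]
which preserves colimits. Its right adjoint is $U = \Map(\ast, -)$. The
functor $\Pi$ is left Quillen on simplicial sets and preserves the point, so
it presents $\St$. Hence $U(G)$ is the classifying space of $G$. Its homotopy
groups are those of $G$, and $X \to U\St(X)$ is an equivalence on fundamental
groupoids \cite{BHS}.
\end{tparagr}

\begin{rem}
The functor of \cite{Ara} from strict to Grothendieck $\infty$-groupoids does
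not change underlying globular sets, so its left adjoint sends disks and
spheres to disks and spheres. Granting the homotopy hypothesis
\cite{Hen, OAI}, this left adjoint is therefore another presentation of
$\St$. Nothing below depends on this remark.
\end{rem}

\begin{tparagr}{Families}\label{par:fam}
For an $\infty$-category $\V$, let $\Fam(\V)$ be the $\infty$-category of
pairs $(B, M)$, where $B$ is a $1$-type and $M : B \to \V$ is a functor. A
morphism $(B, M) \to (B', M')$ consists of a map $f : B \to B'$ and a
morphism $M \to f^*M'$.

If $\V$ is symmetric monoidal, so is $\Fam(\V)$, for the external product
$(B \times B', M \boxtimes M')$. Every $B$ is a coalgebra in a unique way,
and restricting external products along its diagonals gives the pointwise
tensor product. Hence
\[ \Coalg(\Fam(\V)) \simeq \Fam(\Coalg(\V)). \]

Suppose that $\V$ is cocomplete and let $e$ be an object of $\V$. To a space
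$X$ we attach the family $(\Pi_1 X, (X_b \otimes e)_b)$. We have
\begin{equation}\label{eq:fam}
\Map\big((\Pi_1 X, (X_b \otimes e)_b), (B, M)\big) \simeq
\Map\Big(X, \colim_{b' \in B} \Map_\V(e, M_{b'})\Big).
\end{equation}
Indeed, both sides lie over $\Map(\Pi_1 X, B)$, with fibre
$\lim_b \Map(X_b, \Map(e, M_{f(b)}))$ at $f$. Taking $e = \Z$ in $\D$ or in
$\Coalg(\D)$, we get the family of chains on universal covers
\[ \Ct(X) = \big(\Pi_1 X, (C_*(X_b))_b\big). \]
By \eqref{eq:fam}, the functor $\Ct$ preserves colimits in both cases.
\end{tparagr}

\begin{thm}[Whitehead, Brown--Higgins]\label{thm:BH}
To a strict $\infty$-groupoid $G$ one can functorially attach a nonnegatively
graded chain complex $\nabla G$ of modules over its fundamental groupoid, in
such a way that:
\begin{enumerate}
\item the functor $\nabla$ is symmetric monoidal for the external tensor
product, and sends cofibrant objects to complexes of projective modules;
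\item for a CW complex $X$, the complex $\nabla\Pi(X)$ is naturally the
family of cellular chain complexes of the universal covers of $X$;
\item for $n \ge 2$, the map $\pi_n(\Pi(X), x) \to H_n((\nabla\Pi(X))_x)$,
which sends a pointed morphism $u : \Pi(S^n) \to \Pi(X)$ to the image of the
fundamental class under $\nabla u$, is bijective.
\end{enumerate}
\end{thm}

\begin{proof}
See \cite{BH90}, or Chapters 7 to 9 of \cite{BHS}.
\end{proof}

\begin{prop}\label{prop:nabla}
The functor $\nabla$ induces a functor
\[ \nabla : \Coalg(\Str) \to \Fam(\Coalg(\D^+)) \]
such that $\nabla\St \simeq \Ct$. It is fully faithful on the objects of the
form $\St(X)$.
\end{prop}

Here $\St(X)$ is a coalgebra because $X$ is one, in a unique way, for the
cartesian product.

\begin{proof}
By Theorem \ref{thm:BH}(1), $\nabla$ is a symmetric monoidal functor from
cofibrant strict $\infty$-groupoids to $\Fam(\D)$. It inverts
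$\Pi([0,1]) \to \ast$ by (2), hence all the projections
$\Pi([0,1]) \otimes G \to G$, hence all homotopy equivalences. As all objects
are fibrant, it inverts the weak equivalences between cofibrant objects. We
get a symmetric monoidal functor $\Str \to \Fam(\D)$ with connective values,
and so a functor on coalgebras.

By (2), $\nabla\St \simeq \Ct$ as functors to $\Fam(\D)$. It follows that
$\nabla\St$ and $\Ct$, seen as functors to coalgebras, both preserve
colimits. They agree on the point, so they are equivalent.

Let $1 = (\ast, \Z)$ be the unit of $\Fam(\D)$. Since the unit of $\Str$ is
terminal, $\nabla$ lifts to a symmetric monoidal functor
$\Str \to \Fam(\D)_{/1}$, and $\Fam(\D)_{/1}$ has the same coalgebras as
$\Fam(\D)$. The objects $\St(X)$ are closed under tensor products. It thus
suffices to show that
\[ \Map_{\Str}(\St(X), \St(Y)) \to \Map_{\Fam(\D)_{/1}}(\Ct(X), \Ct(Y)) \]
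is an equivalence. Both sides turn colimits in $X$ into limits, so we may
assume that $X$ is a point. The source is then $U\St(Y)$. The target lies
over $\Pi_1 Y$, and its fibre at $b$ is the component of
$\Omega^\infty C_*(Y_b)$ of augmentation $1$, which is simply connected. So
both sides have the fundamental groupoid of $Y$, compatibly with the maps
from $Y$. On $\pi_n$ for $n \ge 2$, our map is the bijection of (3).
\end{proof}

\section{Diagonals}

\begin{tparagr}{Strict $\infty$-groupoids with a diagonal}
A \emph{strict $\infty$-groupoid with a diagonal} is an object of
$\Coalg(\Str)$. It is a strict $\infty$-groupoid $G$ with a morphism
$G \to G \otimes G$ which is counital, coassociative and cocommutative up to
coherent homotopy. The tensor product is not the cartesian product, so this
is additional structure. From now on $\St(X)$ carries its diagonal, which is
induced by a cellular approximation of the diagonal of $X$.
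\end{tparagr}

\begin{tparagr}{Completions}
We call a space \emph{complete} if it is local for the homology theory
$\bigoplus_p H_*(-; \Fp)$. Complete spaces are closed under limits. If $Y$ is
nilpotent, its localization for this theory is the product
$\widehat{Y} = \prod_p Y^\wedge_p$ of its $p$-completions \cite{Bou, BK}.

For an arbitrary space $Y$, we denote by $\overline{Y}$ its \emph{fibrewise
completion}, that is, the space over $\Pi_1 Y$ with fibres $\widehat{Y_b}$.
These fibres are simply connected. We denote by $L_0\overline{Y}$ the space
of null-homotopic free loops in $\overline{Y}$. It maps to $\overline{Y}$ by
evaluation at the base point of the circle.
\end{tparagr}

Here are the two results of the paper.

\begin{thmA}
Let $X$ and $Y$ be arbitrary spaces.
\begin{enumerate}
\item The spaces $X$ and $Y$ are equivalent if and only if $\St(X)$ and
$\St(Y)$ are equivalent as strict $\infty$-groupoids with a diagonal.
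\item There is a natural equivalence
\[ \Map_{\Coalg(\Str)}(\St(X), \St(Y)) \simeq
   \Map\big(X, Y \times_{\overline{Y}} L_0\overline{Y}\big), \]
under which the functor $\St$ corresponds to the inclusion of constant loops.
In particular, $\Map(X, Y)$ is a natural retract of this space.
\item The functor $\St$ lifts to a fully faithful functor from $\Spc$ to the
$\infty$-category of strict $\infty$-groupoids with a diagonal and a
trivialization of Frobenius, defined in paragraph~\ref{par:frob}.
\end{enumerate}
\end{thmA}

\begin{thmB}
There exists a commutative ring $R$ such that, for every space $X$ and every
nilpotent space $Y$ of finite type, the map
\[ \Map(X, Y) \to \Map_{\Alg_R}\big(C^*(Y; R), C^*(X; R)\big) \]
is an equivalence.
\end{thmB}

\noindent They are proved in Sections \ref{sec:main} and \ref{sec:ring}
respectively.

\section{The points of a coalgebra}

\begin{tparagr}{Functors of coefficients}
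Let $\PP = \mathrm{Ind}((\D^b)^{\mathrm{op}})$ be the $\infty$-category of
exact functors from $\D^b$ to spectra. (The values of these functors are
taken in a larger universe, a point we will not mention again.) Limits and
colimits in $\PP$ are computed pointwise. We write $h^M = \map(M, -)$. Day
convolution makes $\PP$ presentably symmetric monoidal, with
$h^M \otimes h^{M'} \simeq h^{M \otimes M'}$ and unit $\one = h^{\Z}$. Its
algebras are the exact lax symmetric monoidal functors (see
\cite[Sections 2.2.6 and 4.8.1]{HA}).

The $\infty$-category $\PP$ is $\Z$-linear, so its objects take values in
$\D$. The functor $\D \to \PP$, $V \mapsto V \otimes \one$, is symmetric
monoidal and left adjoint to evaluation at $\Z$, and
$(V \otimes F)(M) = V \otimes F(M)$. In particular, a commutative ring
$\Lambda$ defines an algebra $\Lambda \otimes \one$ of $\PP$.

The formula $h^C = \map(C, -)$ defines an object of $\PP$ for every $C$ in
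$\D^+$. Since it is only evaluated on bounded complexes, we have:
\begin{itemize}
\item[(a)] if $C \to C_m$ is a compatible system of maps to a tower, whose
connectivity tends to infinity, then $\colim_m h^{C_m} \simeq h^C$;
\item[(b)] if each homology group of $C$ is finitely generated, then
$\map(C, \Z) \otimes \one \simeq h^C$.
\end{itemize}
\end{tparagr}

\begin{lemma}\label{lem:h}
The functor $h : (\D^+)^{\mathrm{op}} \to \PP$ is symmetric monoidal and
fully faithful.
\end{lemma}

\begin{proof}
It is the composite of the Yoneda embedding, which is symmetric monoidal for
Day convolution, and of restriction to $\D^b$, which is lax symmetric
monoidal. The structure map $h^C \otimes h^{C'} \to h^{C \otimes C'}$ is an
equivalence when $C$ and $C'$ are bounded. The general case follows by
applying (a) to the towers $\tau_{\le m}C$, $\tau_{\le m}C'$ and
$\tau_{\le m}C \otimes \tau_{\le m}C'$. By (a) and the Yoneda lemma,
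\[ \Map(h^C, h^{C'}) \simeq \lim_m \Map(C', \tau_{\le m}C) \simeq
\Map(C', C). \qedhere \]
\end{proof}

\begin{tparagr}{Points}\label{par:points}
Let $C$ be a coalgebra in $\D^+$ and $E$ an algebra in $\PP$. The space of
\emph{$E$-points} of $C$ is
\[ C(E) = \Map_{\Alg(\PP)}(h^C, E). \]
It is functorial in $C$ and $E$, and preserves limits in $E$. By Lemma
\ref{lem:h},
\[ C(\one) \simeq \Map_{\Coalg(\D)}(\Z, C). \]

For a space $Y$, we set $\OO(Y) = h^{C_*(Y)}$ and $Y(E) = C_*(Y)(E)$. The
algebra $\OO(Y)$ is the limit of the constant diagram $\one$ indexed by $Y$,
that is, the functor $M \mapsto C^*(Y; M)$. Since $\OO(\ast) = \one$ is
initial, the points of $Y$ define a natural map
\[ \eta : Y \to Y(E). \]
If $Y$ is of finite type, then $\OO(Y) \simeq C^*(Y) \otimes \one$ by (b), so
that
\begin{equation}\label{eq:ft}
Y(E) \simeq \Map_{\Alg(\D)}(C^*(Y), E(\Z)).
\end{equation}
\end{tparagr}

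\begin{tparagr}{Postnikov functors}\label{par:post}
Consider the following two operations on nilpotent spaces: taking the fibre
of a map $Y \to K(A, n)$ with $n \ge 2$, and taking the limit of a Postnikov
tower. Every nilpotent space is obtained by these operations from the spaces
$K(N, n)$, with $N$ free abelian and $n \ge 2$. Indeed, a free resolution of
$A$ exhibits $K(A, n)$ as the fibre of a map $K(N_1, n+1) \to K(N_0, n+1)$,
and each Postnikov stage of a nilpotent space is a finite tower of principal
fibrations. For spaces of finite type, finitely generated groups $N$ suffice.

We say that a functor from nilpotent spaces to spaces is \emph{Postnikov} if
it preserves the point and these two kinds of limits. A morphism of Postnikov
functors which is an equivalence on the $K(N, n)$ is thus an equivalence.
Rationalization, $p$-completion and completion are Postnikov functors, by the
nilpotent fibration lemma and the description of their homotopy groups
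\cite[Chapters II, V and VI]{BK}.
\end{tparagr}

\begin{prop}\label{prop:post}
For every algebra $E$ in $\PP$, the functor $Y \mapsto Y(E)$ preserves finite
products and is Postnikov.
\end{prop}

\begin{proof}
It suffices to see that $\OO$ turns these limits into colimits of algebras.
For products this is the K\"unneth formula and Lemma \ref{lem:h}. For
Postnikov towers it is (a).

Let $Y'$ be the fibre of a map $Y \to B$ with $B$ simply connected. By the
Eilenberg--Moore theorem, which needs no finiteness hypothesis in homology
\cite{Dwy}, we have $C_*(Y') \simeq \Tot C_*(Y \times B^\bullet)$. The fibre
of $\Tot_s \to \Tot_{s-1}$ is $C_*(Y) \otimes \Cb_*(B)^{\otimes s}[-s]$,
which is $s$-connective. So (a) gives
$\OO(Y') \simeq \colim_s h^{\Tot_s}$. This colimit is the geometric
realization of $\OO(Y \times B^\bullet)$, which is the bar construction
computing $\OO(Y) \otimes_{\OO(B)} \one$.
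\end{proof}

\section{Weak powers}

In this section, $I$ is a set and $N = \Z^{(I)}$ is the free abelian group
with basis $(e_i)_{i \in I}$. We regard $N$ as a commutative ring without
unit in which the $e_i$ are orthogonal idempotents. We choose a total order
on $I$ and denote by $I_s \subset I^s$ the set of strictly increasing
$s$-tuples. The goal is to compute the points of spaces such as $K(N, n)$.

\begin{tparagr}{The functor $T$}
If $E$ is an algebra in $\PP$, then $E(N)$ is a non-unital algebra in $\D$,
because $E$ is lax symmetric monoidal. The functor $E \mapsto E(N)$ preserves
limits and filtered colimits. It therefore has a left adjoint $T$:
\[ \Map_{\Alg(\PP)}(T(A), E) \simeq \Mapnu(A, E(N)). \]
The unit $A \to T(A)(N)$ corresponds to a morphism
$A \otimes h^N \to T(A)$ of $\PP$. The projection
$N^{\otimes s} = \Z^{(I^s)} \to \Z^{(I_s)}$ and the multiplication of $T(A)$
then give morphisms
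\[ A^{\otimes s} \otimes h^{\Z^{(I_s)}} \to (A \otimes h^N)^{\otimes s}
\to T(A)^{\otimes s} \to T(A). \]
\end{tparagr}

\begin{lemma}\label{lem:T}
For every non-unital algebra $A$ in $\D$, the resulting morphism
\[ \psi : \bigoplus_{s \ge 0} A^{\otimes s} \otimes h^{\Z^{(I_s)}} \to T(A) \]
is an equivalence in $\PP$.
\end{lemma}

\begin{proof}
Both sides preserve sifted colimits in $A$. We may thus assume that $A$ is
free, say $A = \bigoplus_{m \ge 1} (V^{\otimes m})_{h\Sigma_m}$. By
adjunction, $T(A)$ is then the free algebra
\[ \Sym(V \otimes h^N) = \bigoplus_{m \ge 0}
   \big(V^{\otimes m} \otimes h^{\Z^{(I^m)}}\big)_{h\Sigma_m}. \]
The unit $A \to T(A)(N)$ is multiplicative. So on the $m$-th summand of $A$,
the morphism $A \otimes h^N \to T(A)$ is induced by the multiplication
$N^{\otimes m} \to N$. This is the projection of $\Z^{(I^m)}$ onto the
constant tuples.

The source of $\psi$ is a sum indexed by the sequences
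$\mu = (m_1, \dots, m_s)$ of positive integers. Set $m = m_1 + \dots + m_s$
and $\Sigma_\mu = \Sigma_{m_1} \times \dots \times \Sigma_{m_s}$. Embed $I_s$
in $I^m$ by repeating the $l$-th entry $m_l$ times. By the above, the
restriction of $\psi$ to the summand of index $\mu$ is the morphism
\begin{equation}\label{eq:mu}
\big(V^{\otimes m} \otimes h^{\Z^{(I_s)}}\big)_{h\Sigma_\mu} \to
\big(V^{\otimes m} \otimes h^{\Z^{(I^m)}}\big)_{h\Sigma_m}
\end{equation}
induced by the projection of $\Z^{(I^m)}$ onto this copy of $\Z^{(I_s)}$.

Now fix $m$. Sorting the entries of a tuple gives an isomorphism of
$\Sigma_m$-sets
\[ I^m \cong \coprod_{m_1 + \dots + m_s = m}
   (\Sigma_m / \Sigma_\mu) \times I_s. \]
There are finitely many $\mu$ and finitely many cosets, and $h$ preserves
finite sums. Hence $h^{\Z^{(I^m)}}$ is the sum over $\mu$ of the objects
induced from $h^{\Z^{(I_s)}}$ along $\Sigma_\mu \subset \Sigma_m$. The
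morphisms \eqref{eq:mu} are therefore the inclusions of a direct sum
decomposition of their target.
\end{proof}

\begin{tparagr}{Weak powers}
Let $K$ be a pointed simplicial set. Its \emph{weak power}
$K^{(I)} \subset K^I$ consists of the simplices all but finitely many of
whose coordinates are at the base point. It is the filtered union of the
$K^S$ for $S \subset I$ finite. If $a$ is a function on the $q$-simplices of
$K$ which vanishes at the base point, then
\[ (y_i)_{i \in I} \longmapsto \sum_{i} a(y_i)\, e_i \]
is a function from the $q$-simplices of $K^{(I)}$ to $N$. This defines a
morphism of cosimplicial commutative rings without unit. Its totalization is
a morphism of non-unital algebras
$\Cb^*(K) \to C^*(K^{(I)}; N) = \OO(K^{(I)})(N)$, whence a morphism of
algebras
\[ \chi : T(\Cb^*(K)) \to \OO(K^{(I)}). \]
It is natural in $K$ and with respect to inclusions of sets of indices.
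\end{tparagr}

\begin{thm}\label{thm:weak}
If $K$ is connected and of finite type, then $\chi$ is an equivalence. In
other words, for every algebra $E$ in $\PP$,
\[ K^{(I)}(E) \simeq \Mapnu\big(\Cb^*(K), E(N)\big). \]
\end{thm}

\begin{proof}
By Lemma \ref{lem:T}, it suffices to show that $\chi\psi$ is an equivalence.
By (b) and Lemma \ref{lem:h}, the $s$-th summand of its source is $h^{D_s}$,
where
\[ D_s = \Cb_*(K)^{\otimes s} \otimes \Z^{(I_s)} =
   \bigoplus_{S \subset I,\ |S| = s} \Cb_*(K^{\wedge S}). \]
The complex $D_s$ is $s$-connective. So $\bigoplus_s D_s = \prod_s D_s$, and
$\bigoplus_s h^{D_s} \simeq h^{\bigoplus_s D_s}$ by (a). As $h$ is fully
faithful, $\chi\psi$ comes from a morphism of complexes
\[ C_*(K^{(I)}) \to \bigoplus_{S \subset I \text{ finite}}
   \Cb_*(K^{\wedge S}). \]
By construction, its component of index $S$ is induced by the projection
$K^{(I)} \to K^S \to K^{\wedge S}$. These components determine its effect on
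homology. For finite $I$, this effect is an isomorphism by the K\"unneth
formula. The general case follows by passing to the filtered colimit.
\end{proof}

\section{Rational and $p$-adic points}

In the sequel, $N$ is a free abelian group with a chosen basis $I$, and
$n \ge 2$. We realize $K(\Z, n)$ as a simplicial abelian group, so that
$K(N, n) = K(\Z, n)^{(I)}$.

\begin{tparagr}{The fundamental class}\label{par:iota}
The fundamental class in $H^n(K(N, n); N)$ is a morphism
$h^{N[n]} \to \OO(K(N, n))$. It induces a map
\[ \iota : K(N, n)(E) \to \Omega^\infty(E(N)[n]), \]
natural in $E$. The composite $\iota\eta$ is induced by the unit
$N \to E(N)$. Under Theorem \ref{thm:weak}, the map $\iota$ is evaluation on
the fundamental class of $K(\Z, n)$.
\end{tparagr}

\begin{prop}\label{prop:rat}
If $E$ is an algebra over $\bQ = \Q \otimes \one$, then $\iota$ is an
equivalence. For every nilpotent space $Y$, the map $\eta : Y \to Y(\bQ)$ is
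a rationalization.
\end{prop}

\begin{proof}
The non-unital algebra $\Cb^*(K(\Z, n)) \otimes \Q$ is free over $\Q$ on the
fundamental class, so the first assertion follows from Theorem
\ref{thm:weak}. It gives the second one for $Y = K(N, n)$. By Proposition
\ref{prop:post}, $Y(\bQ)$ is then local for rational homology for every
nilpotent $Y$. So $\eta$ induces a morphism of Postnikov functors
$Y_\Q \to Y(\bQ)$, which is an equivalence by paragraph \ref{par:post}.
\end{proof}

\begin{thm}[Mandell]\label{thm:mandell}
Let $p$ be a prime and $K_j = K(\Z/p^j, n)$. The $\Fp$-algebra
$C^*(K_j; \Fp)$ is compact, its cotangent complex vanishes, and the canonical
map
\[ K_j \to \Map_{\Alg_{\Fp}}(C^*(K_j; \Fp), \Fpb) \]
is an equivalence. Moreover,
$C^*(K(\Z, n); \Fp) \simeq \colim_j C^*(K_j; \Fp)$.
\end{thm}

\begin{proof}
See \cite{Man01}, or \cite[Section 2]{DAG} for an account over $\Fp$ in the
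present language. The point is that $C^*(K_1; \Fp)$ is obtained from the free
algebra on a class $x$ by killing $x - P^0x$. The case $j > 1$ follows by the
Eilenberg--Moore theorem.
\end{proof}

\begin{tparagr}{Witt vectors}
Let $W_p$ be the ring of Witt vectors of $\Fpb$. We define algebras in $\PP$
by
\[ \bW_p = \lim_r\, (W_p/p^r \otimes \one)
   \quad\text{and}\quad \bW = \prod_p \bW_p. \]
Thus $\bW_p(M)$ is the $p$-completion of $W_p \otimes M$.
\end{tparagr}

The next result is, in substance, a combination of theorems of Bachmann and
Burklund \cite{BB} and of Riedel \cite{Rie}. We deduce the form we need from
Theorem \ref{thm:weak}.

\begin{prop}\label{prop:padic}
For every nilpotent space $Y$, the map $\eta : Y \to Y(\bW)$ is a completion.
\end{prop}

\begin{proof}
As in the proof of Proposition \ref{prop:rat}, it suffices to treat
$Y = K(N, n)$. We show that $Y \to Y(\bW_p)$ is a $p$-completion for each
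$p$. Set $K = K(\Z, n)$ and $J_r = N \otimes W_p/p^r$. By Theorem
\ref{thm:weak}, $Y(W_p/p^r \otimes \one)$ is the fibre of
\[ \Map_{\Alg(\D)}(C^*(K), \Z \oplus J_r) \to \Map_{\Alg(\D)}(C^*(K), \Z) \]
at the augmentation. By Theorem \ref{thm:mandell}, the cotangent complex of
$C^*(K)$ over $\Z$ vanishes modulo $p$, so $p$ acts invertibly on it. For
$r \ge 1$, the map $\Z \oplus J_{r+1} \to \Z \oplus J_r$ is a square-zero
extension whose kernel is killed by $p$. Morphisms out of $C^*(K)$ therefore
lift uniquely along it \cite[Section 7.4.1]{HA}. It follows that
$Y(\bW_p) \simeq Y(E)$, where $E = \Fpb \otimes \one$.

By Theorem \ref{thm:weak} and the last assertion of Theorem
\ref{thm:mandell}, we have $Y(E) \simeq \lim_j K_j^{(I)}(E)$. The non-unital
ring $E(N)$ is the filtered union of the $\Fpb^S$ for $S \subset I$ finite.
So Theorem \ref{thm:weak} and the compactness of $C^*(K_j; \Fp)$ give
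\[ K_j^{(I)}(E) \simeq \colim_S K_j^S(E). \]
Now $\eta : K_j^S \to K_j^S(E)$ is an equivalence, by \eqref{eq:ft}, Theorem
\ref{thm:mandell} and preservation of finite products. Hence
$\eta : Y \to Y(E)$ is the map $K(N, n) \to \lim_j K(N/p^j, n)$, which is a
$p$-completion.
\end{proof}

\section{Integral points}

In this section, $Y$ is a nilpotent space. All the maps and homotopies are
natural in $Y$, in the sense of $\infty$-categories. This will be essential
in Section \ref{sec:main}.

\begin{tparagr}{The arithmetic square}\label{par:arith}
Set $\bZ = \lim_m (\Z/m \otimes \one)$ and $\bA = \Q \otimes \bZ$, and let
$j : \bZ \to \bA$ be the canonical morphism. Evaluating on a complex, we see
that $\one \simeq \bZ \times_{\bA} \bQ$. Hence
\begin{equation}\label{eq:arith}
Y(\one) \simeq Y(\bZ) \times_{Y(\bA)} Y(\bQ).
\end{equation}

The Frobenius automorphisms $\varphi$ of the $W_p$ define an action of $\Z$
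on $\bW$. The sequences
\[ 0 \to \Z/p^r \to W_p/p^r \xrightarrow{1 - \varphi} W_p/p^r \to 0 \]
are exact, so $\bZ \simeq \bW^{h\Z}$ and $Y(\bZ) \simeq Y(\bW)^{h\Z}$. By
Proposition \ref{prop:padic}, this space is complete. Thus $\eta$ extends
uniquely to a map
\[ s : \widehat{Y} \to Y(\bZ). \]
The composite $\widehat{Y} \to Y(\bZ) \to Y(\bW)$ is an equivalence, and it
is equivariant for the trivial action of $\Z$ on $\widehat{Y}$.
\end{tparagr}

\begin{lemma}\label{lem:square}
The following square is cartesian:
\[
\xymatrix{
Y \ar[r]^-{\eta} \ar[d] & Y(\bQ) \ar[d] \\
\widehat{Y} \ar[r]^-{js} & Y(\bA).
}
\]
\end{lemma}

\begin{proof}
Its four corners are Postnikov functors, so we may assume that $Y = K(N, n)$.
Set $\widehat{N} = \lim_m N/m$, so that $\widehat{Y} = K(\widehat{N}, n)$.
The composite $\iota s : K(\widehat{N}, n) \to K(\widehat{N}, n)$ extends the
canonical map from $K(N, n)$, hence is the identity. By Proposition
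\ref{prop:rat} and the naturality of $\iota$, the four corners are
Eilenberg--Mac Lane spaces of degree $n$, and on $\pi_n$ the square consists
of the canonical maps between $N$, $N \otimes \Q$, $\widehat{N}$ and
$\widehat{N} \otimes \Q$. The result follows from the exact sequence
\[ 0 \to N \to \widehat{N} \oplus (N \otimes \Q) \to
   \widehat{N} \otimes \Q \to 0. \qedhere \]
\end{proof}

\begin{lemma}\label{lem:loops}
Regard the free loop space $\widehat{Y}^{S^1}$ as a space over $Y(\bA)$ by
means of $js \circ \mathrm{ev}$. There is an equivalence
\[ \alpha : \widehat{Y}^{S^1} \to Y(\bZ) \]
over $Y(\bA)$, whose restriction to constant loops is $s$, as a map over
$Y(\bA)$. Its underlying map is obtained from $\widehat{Y} \simeq Y(\bW)$ by
taking homotopy fixed points.
\end{lemma}

\begin{proof}
Taking homotopy fixed points of $\bZ \to \bW$, where $\Z$ acts trivially on
the source, gives a morphism of $\bZ$-algebras
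\[ \theta : \bZ^{S^1} \to \bW^{h\Z} \simeq \bZ. \]
Let $\alpha$ be the composite
\[ \widehat{Y}^{S^1} \xrightarrow{\ s^{S^1}\ } Y(\bZ)^{S^1} \simeq
   Y(\bZ^{S^1}) \xrightarrow{\ \theta\ } Y(\bZ). \]
It is the map induced on homotopy fixed points by the equivariant equivalence
$\widehat{Y} \to Y(\bW)$. It is thus an equivalence.

Since $\bZ^{S^1} \simeq C^*(S^1) \otimes \bZ$, the space of morphisms of
$\bZ$-algebras from $\bZ^{S^1}$ to $\bA$ is
\[ \Map_{\Alg(\D)}(C^*(S^1), \Zh \otimes \Q) \simeq K(\Zh \otimes \Q, 1), \]
because $C^*(S^1; \Q)$ is free on a class of degree one. This space is
connected. We choose, once and for all, a homotopy of morphisms of
$\bZ$-algebras from $j\theta$ to $j \circ \mathrm{ev}$. It induces a homotopy
\[ j\alpha \simeq j \circ \mathrm{ev} \circ s^{S^1} = js \circ \mathrm{ev}, \]
which makes $\alpha$ a map over $Y(\bA)$. As our homotopy is a homotopy under
$\bZ$, the restriction of $\alpha$ to constant loops is $s$ over $Y(\bA)$.
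\end{proof}

\begin{thm}\label{thm:int}
For every nilpotent space $Y$, there is a natural equivalence
\[ Y(\one) \simeq Y \times_{\widehat{Y}} \widehat{Y}^{S^1} \]
under which $\eta$ is the inclusion of constant loops. Let
$r : Y(\one) \to Y$ be the first projection. For $E = \bQ$ and $E = \bW$, the
composite $\eta r : Y(\one) \to Y(E)$ is the map induced by $\one \to E$.
\end{thm}

\begin{proof}
By \eqref{eq:arith} and Lemmas \ref{lem:loops} and \ref{lem:square},
\[ Y(\one) \simeq \widehat{Y}^{S^1} \times_{Y(\bA)} Y(\bQ) \simeq
   \widehat{Y}^{S^1} \times_{\widehat{Y}}
   \big(\widehat{Y} \times_{Y(\bA)} Y(\bQ)\big) \simeq
   \widehat{Y}^{S^1} \times_{\widehat{Y}} Y. \]
By Lemma \ref{lem:square}, the map $\eta : Y \to Y(\one)$ is the base change
of $s$ along $Y(\bQ) \to Y(\bA)$. It is thus the inclusion of constant loops,
by Lemma \ref{lem:loops}. The above equivalences commute with the projections
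to $Y(\bQ)$, which proves the last assertion for $\bQ$. For $\bW$, it follows
from the fact that $\alpha$ identifies $Y(\bZ) \to Y(\bW)$ with
$\mathrm{ev} : \widehat{Y}^{S^1} \to \widehat{Y}$.
\end{proof}

\begin{coro}\label{cor:nil}
Let $X$ and $Y$ be nilpotent spaces and let $f : C_*(X) \to C_*(Y)$ be an
equivalence of coalgebras. Then the composite
\[ g : X \xrightarrow{\ \eta\ } X(\one) \xrightarrow{\ f\ } Y(\one)
   \xrightarrow{\ r\ } Y \]
is an equivalence.
\end{coro}

\begin{proof}
For $E = \bQ$ and $E = \bW$, the theorem gives a commutative square
\[
\xymatrix{
X \ar[r]^g \ar[d]_\eta & Y \ar[d]^\eta \\
X(E) \ar[r]^f_\sim & Y(E).
}
\]
By Propositions \ref{prop:rat} and \ref{prop:padic}, the map $g$ is an
isomorphism on homology with coefficients in $\Q$ and in every $\Fp$. It is
thus an integral homology isomorphism between nilpotent spaces, hence an
equivalence.
\end{proof}

\begin{rem}
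For spaces of finite type, Theorem \ref{thm:int} and Corollary \ref{cor:nil}
are essentially the results of \cite{Man06}.
\end{rem}

\section{A ring over which cochains are fully faithful}\label{sec:ring}

Set $W = \prod_p W_p$, and write $\Lambda_\Q = \Lambda \otimes \Q$ for a ring
$\Lambda$. The ring $W_\Q$ embeds in the product of the fields $W_p[1/p]$,
and its cardinality is $\mathfrak{c} = 2^{\aleph_0}$. Its subring of elements
fixed by $\varphi$ is $\Zh_\Q$.

\begin{lemma}\label{lem:generic}
Let $F \subset W_\Q$ be a $\Q$-subalgebra of cardinality less than
$\mathfrak{c}$ such that $F \cap \Zh_\Q = \Q$. Let $w$ be an element of
$W_\Q$ which is not in $F + \Zh_\Q$. There exists $a$ in $\Zh$ such that
$F[w + a] \cap \Zh_\Q = \Q$.
\end{lemma}

\begin{proof}
Let $P = c_d t^d + \dots + c_0$ be a polynomial of degree $d \ge 1$ over $F$.
Let $\Delta_P \in W_\Q[t]$ be obtained by applying $1 - \varphi$ to each
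coefficient of the polynomial $P(w + t)$. For $a$ in $\Zh$, we have
\[ \Delta_P(a) = (1 - \varphi)(P(w + a)). \]
We claim that $\Delta_P \ne 0$. Otherwise the coefficients of $P(w + t)$ lie
in $\Zh_\Q$. The leading one, $c_d$, is then a nonzero rational number. The
next one is $dc_dw + c_{d-1}$, so $w$ is in $F + \Zh_\Q$, a contradiction.

Choose a prime $p(P)$ at which the component of $\Delta_P$ is nonzero. This
component is a polynomial over a field, so it has finitely many roots. There
are fewer than $\mathfrak{c}$ polynomials $P$. For each prime $p$, we can
therefore choose $a_p \in \Z_p$ which is not a root of the $p$-component of
any $\Delta_P$ with $p(P) = p$. Set $a = (a_p)$. Then $P(w + a)$ is not fixed
by $\varphi$ for any nonconstant $P$. Hence
$F[w + a] \cap \Zh_\Q = F \cap \Zh_\Q = \Q$.
\end{proof}

\begin{prop}\label{prop:ring}
There exists a subring $R \subset W$ such that
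\[ R = R_\Q \cap W, \qquad R_\Q \cap \Zh = \Z, \qquad R_\Q + \Zh = W_\Q. \]
\end{prop}

\begin{proof}
Enumerate $W_\Q$ as $(w_\lambda)_{\lambda < \mathfrak{c}}$. We build an
increasing family of subalgebras $F_\lambda$, of cardinality at most
$\max(|\lambda|, \aleph_0)$, such that $F_\lambda \cap \Zh_\Q = \Q$. We start
from $F_0 = \Q$ and take unions at limit ordinals. If $w_\lambda$ is in
$F_\lambda + \Zh_\Q$, we set $F_{\lambda+1} = F_\lambda$. Otherwise we set
$F_{\lambda+1} = F_\lambda[w_\lambda + a]$, with $a$ given by Lemma
\ref{lem:generic}.

The union $F$ satisfies $F \cap \Zh_\Q = \Q$ and $F + \Zh_\Q = W_\Q$. Set
$R = F \cap W$, so that $R_\Q = F$. We conclude using $\Q \cap \Zh = \Z$ and
$\Q + \Zh = \Zh_\Q$.
\end{proof}

\begin{rem}
The ring $R$ is torsion-free and $R/p \cong \Fpb$ for every prime $p$. It
fits in a global Artin--Schreier sequence
$0 \to \Z \to R \xrightarrow{1 - \varphi} W \to 0$. Its construction uses the
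axiom of choice and is not canonical.
\end{rem}

\begin{thm}\label{thm:ring}
Let $R$ be as in Proposition \ref{prop:ring}. For every space $X$ and every
nilpotent space $Y$ of finite type, the map
\[ \Map(X, Y) \to \Map_{\Alg_R}\big(C^*(Y; R), C^*(X; R)\big) \]
is an equivalence.
\end{thm}

\begin{proof}
Both sides turn colimits in $X$ into limits, so we may assume that $X$ is a
point. Write $Y(\Lambda)$ for $Y(\Lambda \otimes \one)$. Since
$C^*(Y; R) \simeq C^*(Y) \otimes R$, our map is $\eta : Y \to Y(R)$, by
\eqref{eq:ft}. By paragraph \ref{par:post} and Proposition \ref{prop:post},
we may assume that $Y = K(\Z, n)$.

We have $W \cap R_\Q = R$ and $W + R_\Q = W_\Q$. So $R$ is the homotopy
pullback of $W \to W_\Q \leftarrow R_\Q$, and
\[ Y(R) \simeq Y(W) \times_{Y(W_\Q)} Y(R_\Q). \]
By Proposition \ref{prop:rat}, $\iota$ identifies $Y(R_\Q) \to Y(W_\Q)$ with
$K(R_\Q, n) \to K(W_\Q, n)$. As $\bW(\Z) = W$, we have
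$Y(W) \simeq Y(\bW) \simeq K(\Zh, n)$, by \eqref{eq:ft} and Proposition
\ref{prop:padic}. On $\pi_n$, the map $Y(W) \to Y(W_\Q)$ factors through the
homomorphism $\Zh \to W$ induced by $\iota$. This homomorphism extends
$\Z \to W$. It is the inclusion, because $\Zh/\Z$ is divisible and $W$ has no
nonzero divisible subgroup.

The only possibly nonzero homotopy groups of $Y(R)$ are therefore
\[ \pi_n = \Zh \cap R_\Q = \Z \quad\text{and}\quad
   \pi_{n-1} = W_\Q/(\Zh + R_\Q) = 0, \]
and $\eta$ induces the identity of $\Z$ on $\pi_n$.
\end{proof}

This is Theorem B. It extends at once to arbitrary fundamental groups.

\begin{coro}
The functor $Y \mapsto (\Pi_1 Y, (C^*(Y_b; R))_b)$, with values in
$\Fam(\Alg_R^{\mathrm{op}})$, is fully faithful on the spaces whose homotopy
groups $\pi_n$ are finitely generated for $n \ge 2$.
\end{coro}

\begin{proof}
Apply \eqref{eq:fam} with $e = R$, and Theorem \ref{thm:ring} to the spaces
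$Y_b$.
\end{proof}

\section{Strict $\infty$-groupoids with a diagonal classify homotopy
types}\label{sec:main}

\begin{tparagr}{Points of a strict $\infty$-groupoid with a diagonal}
\label{par:ptsG}
Let $G$ be an object of $\Coalg(\Str)$ and write $\nabla G = (B, (C_b)_b)$.
For an algebra $E$ in $\PP$, we set
\[ P_E(G) = \colim_{b \in B} C_b(E). \]
This is a space over $B$ with fibres $C_b(E)$, functorial in $G$ and $E$.

Let $Y$ be a space and $B = \Pi_1 Y$. The results of Section 6 are natural,
so they apply to the diagram $b \mapsto Y_b$ of simply connected spaces.
Paragraph \ref{par:arith} gives a natural equivalence
\begin{equation}\label{eq:PW}
P_{\bW}(\St(Y)) \simeq \overline{Y},
\end{equation}
which is $\Z$-equivariant for the trivial action on $\overline{Y}$. The space
over $B$ with fibres $(\widehat{Y_b})^{S^1}$ is
$\overline{Y}^{S^1} \times_{B^{S^1}} B$. As $B$ is a $1$-type,
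$B \to B^{S^1}$ is the inclusion of the components of null-homotopic loops.
As $\Pi_1\overline{Y} = B$, this fibre product is $L_0\overline{Y}$. So
Theorem \ref{thm:int} gives a natural equivalence
\begin{equation}\label{eq:P1}
P_{\one}(\St(Y)) \simeq Y \times_{\overline{Y}} L_0\overline{Y}.
\end{equation}
\end{tparagr}

\begin{thm}\label{thm:main}
Let $X$ and $Y$ be arbitrary spaces. There is a natural equivalence
\[ \Map_{\Coalg(\Str)}(\St(X), \St(Y)) \simeq
   \Map\big(X, Y \times_{\overline{Y}} L_0\overline{Y}\big) \]
under which $\St$ corresponds to the inclusion of constant loops. The first
projection defines a retraction onto $\Map(X, Y)$ which sends equivalences to
equivalences. In particular, the following conditions are equivalent:
\begin{enumerate}
\item $X \simeq Y$;
\item $\St(X) \simeq \St(Y)$ in $\Coalg(\Str)$;
\item $\Ct(X) \simeq \Ct(Y)$ in $\Fam(\Coalg(\D))$.
\end{enumerate}
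\end{thm}

\begin{proof}
By Proposition \ref{prop:nabla}, formula \eqref{eq:fam} and paragraph
\ref{par:points},
\[ \Map(\St(X), \St(Y)) \simeq \Map(\Ct(X), \Ct(Y)) \simeq
   \Map\big(X, P_{\one}(\St(Y))\big), \]
and $\St$ corresponds to composition with the map $Y \to P_{\one}(\St(Y))$
given by $\eta$ on each fibre. The first assertion thus follows from
\eqref{eq:P1} and Theorem \ref{thm:int}.

An equivalence $\Ct(X) \to \Ct(Y)$ consists of an equivalence
$u : \Pi_1 X \to \Pi_1 Y$ and of a coherent family of equivalences of
coalgebras $f_b : C_*(X_b) \to C_*(Y_{u(b)})$. Its image under the retraction
is a map $g : X \to Y$ lying over $u$. On the fibre at $b$, this map is
$r f_b \eta$, which is an equivalence by Corollary \ref{cor:nil}. Hence $g$
is an equivalence.
\end{proof}

\begin{rem}
The functor $\St$ to $\Coalg(\Str)$ is thus faithful on homotopy categories.
It is not full. For $Y = S^2$, the space
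$Y \times_{\overline{Y}} L_0\overline{Y}$ has fundamental group $\Zh$. So
the homotopy classes of morphisms $\St(S^1) \to \St(S^2)$ are in bijection
with $\Zh$.
\end{rem}

\begin{tparagr}{Trivializations of Frobenius}\label{par:frob}
Frobenius acts on $P_{\bW}(G)$, so that $P_{\bW}$ is a functor to the
$\infty$-category $\Spc^{B\Z}$ of spaces with an action of $\Z$. A
\emph{trivialization of Frobenius} on $G$ is a trivialization of this action,
that is, a homotopy from $\varphi$ to the identity. (The idea of adding such
a datum is borrowed from \cite{Yuan}.) Strict $\infty$-groupoids with a
diagonal and a trivialization of Frobenius form the $\infty$-category
\[ \Coalg(\Str)^{\varphi = 1} = \Coalg(\Str) \times_{\Spc^{B\Z}} \Spc, \]
where $\Spc \to \Spc^{B\Z}$ gives a space the trivial action. By
\eqref{eq:PW}, the functor $\St$ lifts to this $\infty$-category.
\end{tparagr}

\begin{thm}\label{thm:ff}
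The functor $\St : \Spc \to \Coalg(\Str)^{\varphi = 1}$ is fully faithful.
\end{thm}

\begin{proof}
The space of morphisms from the image of $X$ to the image of $Y$ is
\[ \Map_{\Coalg(\Str)}(\St(X), \St(Y))
   \times_{\Map(\overline{X}, \overline{Y})^{S^1}}
   \Map(\overline{X}, \overline{Y}). \]
The restriction $\Map(\overline{X}, \overline{Y}) \to \Map(X, \overline{Y})$
is an equivalence. Indeed, over a map $u : \Pi_1 X \to \Pi_1 Y$, it is the
limit over $b$ of the equivalences
$\Map(\widehat{X_b}, \widehat{Y_{u(b)}}) \to \Map(X_b, \widehat{Y_{u(b)}})$.
By the naturality of $P_{\one} \to P_{\bW}$, the above fibre product is
therefore the space of maps from $X$ to
\[ P_{\one}(\St(Y)) \times_{P_{\bW}(\St(Y))^{h\Z}} \overline{Y} \simeq
   \big(Y \times_{\overline{Y}} L_0\overline{Y}\big)
   \times_{\overline{Y}^{S^1}} \overline{Y}, \]
where we have used the last assertion of Lemma \ref{lem:loops}. Since
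$L_0\overline{Y}$ is a union of components of $\overline{Y}^{S^1}$ containing
the constant loops, this space projects to $Y$ by an equivalence. By Theorem
\ref{thm:main}, the resulting equivalence with $\Map(X, Y)$ is a retraction
of the map induced by $\St$.
\end{proof}

Theorems \ref{thm:main} and \ref{thm:ff} together are Theorem A. We end with
the conjecture of \cite{RWZ}.

\begin{tparagr}{Simplicial coalgebras}
Consider the simplicial cocommutative coalgebras $C$ over $\Z$, in the strict
sense, which are degreewise flat and satisfy $C_0 = \Z$. A morphism is an
\emph{$\Omega$-quasi-isomorphism} if it induces a quasi-isomorphism on the
cobar constructions of the normalized chains. Rivera, Wierstra and Zeinalian
\cite{RWZ} functorially attach to $C$ a cocommutative bialgebra $\pi(C)$ and
a simplicial cocommutative coalgebra $C^{\mathrm{cov}}$, equal to
$C_q \otimes \pi(C)$ in degree $q$, on which the group-like elements of
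$\pi(C)$ act. If $C = \Z[X]$ for a reduced Kan complex $X$, these are the
group ring of $\pi_1(X)$ and the chains on the universal cover. They prove
that an $\Omega$-quasi-isomorphism induces an isomorphism on $\pi(C)$ and a
quasi-isomorphism on $C^{\mathrm{cov}}$.
\end{tparagr}

\begin{coro}
Let $X$ and $Y$ be reduced Kan complexes. If $\Z[X]$ and $\Z[Y]$ are
connected by a zigzag of $\Omega$-quasi-isomorphisms, then $X$ and $Y$ are
homotopy equivalent.
\end{coro}

\begin{proof}
Taking group-like elements identifies $\pi_1(X)$ and $\pi_1(Y)$ with one
group $\Gamma$. The zigzag then yields a zigzag of $\Gamma$-equivariant
quasi-isomorphisms of degreewise flat simplicial cocommutative coalgebras
between the chains on the two universal covers. Geometric realization is a
symmetric monoidal functor from degreewise flat simplicial abelian groups to
$\D$, because $\Delta^{\mathrm{op}}$ is sifted. We obtain an equivalence
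$\Ct(X) \simeq \Ct(Y)$ in $\Fam(\Coalg(\D))$, and Theorem \ref{thm:main}
applies.
\end{proof}

\end{document}
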